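\documentclass[10pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\FF}{\mathcal{FF}_r}
\newcommand{\FS}{\mathcal{FS}_r}
\newcommand{\CS}{\mathcal{CS}_r}
\newcommand{\PP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\LL}{(\mathcal L)}

\begin{document}

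\title{The boundary of the free factor complex is linearly connected in every rank $r\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina, Chaika and Hensel proved that the Gromov boundary of the free factor complex of $F_r$ is path connected and locally path connected for $r\ge 18$. We prove this for every $r\ge 3$, which is the optimal range. In fact the boundary is linearly connected: any two points are joined by a path whose visual diameter is at most a constant times their distance. We obtain the same conclusion for the boundary of the free splitting complex, and for the boundary of the co-surface graph, which is the space of classes of free arational trees. The paths are built from sequences of elementary Nielsen moves along which a bounded block, controlling a Whitehead graph, is always present.
\end{abstract}

\maketitle

\section{Introduction}

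Let $F_r$ be the free group of rank $r\ge 3$. The \emph{free factor complex} $\FF$ has a vertex for each conjugacy class of nontrivial proper free factors of $F_r$, and its edges record inclusions. Bestvina and Feighn \cite{BF} proved that $\FF$ is Gromov-hyperbolic. Bestvina and Reynolds \cite{BR}, and independently Hamenst\"adt \cite{Ha}, identified $\partial\FF$ with the space of arational $F_r$-trees, where trees with the same dual lamination are identified. Two other hyperbolic $\Out(F_r)$-graphs will concern us. One is the \emph{free splitting complex} $\FS$, whose hyperbolicity is due to Handel and Mosher \cite{HM}. The other is the \emph{co-surface graph} $\CS$ of Dowdall and Taylor \cite{DT}, a model for the intersection graph studied by Mann and Reynolds (see \cite{Ma}). There are natural inclusions
\[
\partial\CS\subset\partial\FF\subset\partial\FS ,
\]
and $\partial\CS$ consists of the classes of those arational trees on which $F_r$ acts freely.

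For surfaces, the analogous space is the boundary of the curve complex, that is, the space of ending laminations. Leininger and Schleimer \cite{LS} showed that it is connected for most surfaces. Gabai \cite{G1} proved that it is path connected and locally path connected for all orientable surfaces of complexity at least two. Wright \cite{Wr} strengthened this to \emph{linear connectivity}: in a visual metric, any two points are joined by a path whose diameter is at most a constant times their distance.

Less is known for free groups. Bestvina, Horbez and Wade \cite{BHW} proved that $\partial\FF$ has dimension at most $2r-2$. Bestvina, Chaika and Hensel \cite{BCH} proved that, for $r\ge 18$, the space $\partial\FF$ is path connected and locally path connected, and that $\FF$ and $\FS$ are one-ended. Their paths are assembled from spaces of measured laminations on surfaces with fundamental group $F_r$. In rank two the role of $\FF$ is played by the Farey graph, whose boundary is totally disconnected. As far as we know, connectivity of $\partial\FF$ has remained open for $3\le r\le 17$, and linear connectivity in every rank. We settle both questions.

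\begin{df}[Property $\LL$]
A hyperbolic graph $\cY$ has \emph{property $\LL$} if there is a constant $C$ such that, for every vertex $o$ and all $\xi,\eta\in\partial\cY$, some path $\alpha\colon[0,1]\to\partial\cY$ from $\xi$ to $\eta$ satisfies
\[
(\alpha(t)\,|\,\xi)_o\ \ge\ (\xi\,|\,\eta)_o-C\qquad\text{for all } t .
\]
Here $(\cdot\,|\,\cdot)_o$ is the Gromov product based at $o$.
\end{df}

Our main result is:

\begin{theor}\label{T:A}
For every $r\ge 3$ the free factor complex $\FF$ has property $\LL$. In particular:
\begin{enumerate}
\item The space $\partial\FF$ is path connected, locally path connected, and linearly connected.
\item The complement of any point of $\partial\FF$ is path connected.
\item The complex $\FF$ is one-ended: the complement of each ball has exactly one unbounded component.
\end{enumerate}
\end{theor}

Surfaces play no part in the proof of Theorem~\ref{T:A}, and the construction can be made to avoid surface trees altogether. This gives the first half of the next result. To our knowledge, neither of the two boundaries in it was known to be path connected in any rank.

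\begin{theor}\label{T:B}
For every $r\ge 3$ the graphs $\CS$ and $\FS$ have property $\LL$, and conclusions (1)--(3) of Theorem~\ref{T:A} hold for them. In particular, the space of classes of free arational $F_r$-trees is path connected and locally path connected.
\end{theor}

Our use of blocks is loosely inspired by an idea of Kapovich and Pfaff \cite{KP}, which builds on earlier work of Pfaff and is used again in \cite{KP2}. They compose elementary Nielsen automorphisms so that no cancellation occurs. A single fixed block in such a composition then controls a Whitehead graph and forces full irreducibility, however the other factors are chosen. They choose the other factors at random. Our blocks are instead subwords of cyclic words, and we deform one basis into another. A single block c cannot be expected to survive a whole deformation, so we always create the next block before destroying the previous one.

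Concretely, let $Z$ be a ball in the graph of primitive conjugacy classes. Suppose that in a basis $x_1,\dots,x_r$ every element of $Z$ contains the block $x_1^2$. The Whitehead graphs of $x_1^2$ and of the primitive element $q=x_1x_2^2\cdots x_r^2$ together form a cycle through all $2r$ vertices. By Whitehead's lemma, $q$ is not adjacent to $Z$, and no neighbor of $Z$ even contains a high power of $q$. In turn, twisting along $q$ produces bases in which every neighbor of $Z$ contains the block $q^2$. Sections~\ref{s:block} and~\ref{s:sat} show that both steps can be performed along paths. Thus a path can be pushed one unit further from a basepoint while moving a bounded distance (Theorem~\ref{T:tech}). In Sections~\ref{s:powers} and~\ref{s:paths} we iterate and pass to the limit.

Several other ideas are borrowed. Obtaining paths in a boundary by repeated pushing goes back to Bestvina and Mess \cite{BM}, and is the scheme of \cite{Wr}. Bounding distance by excluding long subwords is in the spirit of the argument of Kobayashi and Luo for the curve complex (see \cite{MM}). Subwords that obstruct primitivity are studied in \cite{Sh}. Lemma~\ref{L:power} is a version of the principle that large twisting is detected by geodesics, for which see Clay and Pettet \cite{CP}.

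Our construction is one-dimensional. In view of Gabai's results on higher connectivity \cite{G2}, it leaves the following question.

\begin{qst}
For which $k$ and $r$ is $\partial\FF$ both $k$-connected and locally $k$-connected?
\end{qst}

\section{Preliminaries}

Throughout the paper $r\ge 3$ is fixed.

\subsection{Hyperbolic graphs}

Graphs have edges of length one and need not be locally finite. See \cite{V} for the following facts about a $\delta$-hyperbolic graph $\cY$. The Gromov product extends to $\cY\cup\partial\cY$, where
\[
(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-O(1).
\]
For $y\in\cY$ and $\xi\in\partial\cY$ we have $(y|\xi)_o+(o|\xi)_y=d(o,y)+O(1)$. Distinct points $\xi,\eta\in\partial\cY$ are joined by a bi-infinite edge path which is a quasigeodesic with uniform constants, and its vertices $y$ satisfy $(y|\xi)_o\ge(\xi|\eta)_o-O(1)$.

There is $\varepsilon=\varepsilon(\delta)>0$ such that, for every $o$, some symmetric function $\varrho_o$ on pairs of points of $\cY\cup\partial\cY$ satisfies the triangle inequality and
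\begin{equation}\label{E:rho}
\tfrac12e^{-\varepsilon(x|y)_o}\le\varrho_o(x,y)\le e^{-\varepsilon(x|y)_o}.
\end{equation}
Its restriction to $\partial\cY$ is a visual metric. A sequence $y_k\in\cY$ converges to a boundary point exactly when $\varrho_o(y_k,y_l)\to0$ as $k,l\to\infty$. Constants implicit in $O(\cdot)$ never depend on the basepoint $o$. Property $\LL$ is invariant under quasi-isometries, because an inequality $(x|y)_o\ge(x|z)_o-O(1)$ is.

\begin{lem}\label{L:concat}
Let $y_k$, $k\in\Z$, be vertices tending to $\xi\in\partial\cY$ as $k\to-\infty$ and to $\eta\in\partial\cY$ as $k\to\infty$. Let $\alpha_k$ be paths in $\partial\cY$ such that $\alpha_k$ ends where $\alpha_{k+1}$ begins. Suppose that, for all $k$ and $t$,
\[
(y_k|\xi)_o\ge(\xi|\eta)_o-C\quad\text{and}\quad(\alpha_k(t)|y_k)_o\ge d(o,y_k)-C .
\]
Then there is a path from $\xi$ to $\eta$ on which $(\cdot\,|\xi)_o\ge(\xi|\eta)_o-2C-O(1)$.
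\end{lem}

\begin{proof}
Since $d(o,y_k)\to\infty$, the paths $\alpha_k$ converge uniformly to $\xi$ and to $\eta$ at the two ends. So their concatenation extends to a path from $\xi$ to $\eta$. The estimate follows from the hyperbolic inequality and $d(o,y_k)\ge(y_k|\xi)_o$.
\end{proof}

\begin{lem}\label{L:conseq}
Suppose that $\cY$ has property $\LL$, has at least two boundary points, and admits a cobounded isometric group action. Then conclusions (1)--(3) of Theorem~\ref{T:A} hold for $\cY$.
\end{lem}

\begin{proof}
Part (1) follows from \eqref{E:rho}. For (2), let $\xi,\eta,\theta$ be distinct, and let $o$ tend to $\theta$ along a quasigeodesic from $\xi$. Then $(\theta|\xi)_o$ stays bounded and $(\xi|\eta)_o\to\infty$. So the path given by $\LL$ eventually misses $\theta$.

For (3), fix a ball centered at $o$. Two vertices with large Gromov product are joined by a geodesic missing the ball. Hence each boundary point determines a component of the complement, in a locally constant way. By (1) this is always the same component $U$. Fix distinct $\xi_1,\xi_2\in\partial\cY$ and a vertex $y_0$. Given a vertex $y$, choose a group element $g$ with $d(gy_0,y)=O(1)$. For one of $\zeta=g\xi_1,g\xi_2$ we have $(o|\zeta)_y=O(1)$, so $(y|\zeta)_o\ge d(o,y)-O(1)$. Thus all vertices far enough from $o$ lie in $U$.
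\end{proof}

\subsection{Graphs with an action of $\Out(F_r)$}

By a \emph{class} we mean a nontrivial element of $F_r$ up to conjugacy and inversion. We often use the same letter for an element and its class. A class is \emph{primitive} if it is represented by an element of a basis.

The \emph{primitive graph} $\PP$ has the primitive classes as vertices. Two are adjacent if they are represented by distinct elements of one basis. Adjacent vertices lie in a free factor of rank $2<r$. Two primitive classes in a proper free factor have a common neighbor in a complementary factor. Hence $p\mapsto\langle p\rangle$ is an equivariant quasi-isometry $\PP\to\FF$.

A \emph{marked surface} is a compact connected surface with one boundary component, not necessarily orientable, whose fundamental group is identified with $F_r$. The graph $\CS$ has the same vertices as $\PP$, two being adjacent if both are represented by simple closed curves on one marked surface. It contains $\PP$ as a subgraph. The vertices of $\FS$ are the one-edge free splittings of $F_r$, two being adjacent if they have a common refinement.

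We use the following known results.

\begin{prop}\label{P:known}
\leavevmode
\begin{enumerate}
\item \cite{BF,HM,DT} The graphs $\FF$, $\FS$ and $\CS$ are hyperbolic and have infinite boundaries, and $\Out(F_r)$ acts coboundedly on them.
\item \cite{KR,DT} The natural coarsely Lipschitz maps $\FS\to\FF$ and $\PP\to\CS$ send each geodesic to within uniform Hausdorff distance of a geodesic joining the images of its endpoints.
\item \cite[Sections 3 and 4]{DT} These maps identify $\partial\FF$ homeomorphically with an $\Out(F_r)$-invariant subspace of $\partial\FS$, and $\partial\CS$ with the subspace of $\partial\PP=\partial\FF$ given by free arational trees. A sequence converging in $\PP$ to a point of the latter subspace converges in $\CS$ to the same point.
\item \cite[Section 9]{BF} Project a marked graph to the uniformly bounded subset of $\FF$ given by its proper connected noncontractible subgraphs. Then each geodesic segment for the Lipschitz metric on Outer space projects to within uniform Hausdorff distance of a geodesic joining the projections of its endpoints.
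\end{enumerate}
\end{prop}

Let $\cV$ be the set of classes which are either primitive or represented by the boundary of a marked surface. The second kind is needed only for $\CS$.

\begin{lem}\label{L:normal}
If $p$ is primitive and $z\in\cV$ lies in the normal closure $\langle\!\langle p\rangle\!\rangle$, then $z=p$ as classes.
\end{lem}

\begin{proof}
The group $F_r/\langle\!\langle z\rangle\!\rangle$ surjects onto $F_r/\langle\!\langle p\rangle\!\rangle\cong F_{r-1}$. If $z$ is primitive, this surjection is an isomorphism, since $F_{r-1}$ is Hopfian. By a theorem of Magnus \cite[Proposition II.5.8]{LyS}, elements of a free group with the same normal closure define the same class.

Otherwise $F_r/\langle\!\langle z\rangle\!\rangle$ is the fundamental group of a closed surface $S$ with $\dim H^1(S;\Z/2)=r$. The surjection gives a subspace of dimension $r-1>r/2$ on which the cup product vanishes. This contradicts Poincar\'e duality.
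\end{proof}

\subsection{Words and Whitehead graphs}

Given a basis $X$ and a class $z$, choose a cyclically reduced word $z_X$ representing $z$. We say that $z$ \emph{contains} a word $w$ in the basis $X$ if $w$ or $w^{-1}$ is a subword of a power of $z_X$.

\begin{lem}\label{L:bcc}
Given bases $X,Y$, a class $p$ and $m\ge1$, there is $M$ such that every class containing $p_X^M$ in $X$ contains $p_Y^m$ in $Y$.
\end{lem}

\begin{proof}
A class contains a high power of $p_X$ exactly when the axis of one of its representatives has a long overlap with the axis of $p$ in the Cayley tree of $X$. The two Cayley trees are equivariantly quasi-isometric, so long overlaps in one give long overlaps in the other.
\end{proof}

\begin{df}[Avoidance]
A primitive class $p$ \emph{avoids} a set $Z\subseteq\cV$ if, for some basis $X$ and some $M$, no element of $Z$ contains $p_X^M$. By Lemma~\ref{L:bcc} the same then holds in every basis, with another $M$. Let $\cA(Z)$ be the full subgraph of $\PP$ on the classes that avoid $Z$. Note that no vertex of $\cA(Z)$ belongs to $Z$.
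\end{df}

The \emph{Whitehead graph} $\Wh_X(z,z')$ has vertex set $X^{\pm1}$, and has an edge $\{x^{-1},y\}$ whenever $z$ or $z'$ contains the two-letter word $xy$.

\begin{prop}[Whitehead's lemma \cite{Wh,St}]\label{P:Wh}
If $z,z'$ are equal or adjacent vertices of $\PP$, then for every basis $X$ the graph $\Wh_X(z,z')$ is disconnected or has a cut vertex.
\end{prop}

\subsection{Nielsen moves}

Let $\cN$ be the graph whose vertices are the ordered bases $X=(x_1,\dots,x_r)$, up to simultaneous conjugation. We call the class of $x_1$ the \emph{leader} of $X$. Two bases are adjacent if one is obtained from the other by one of the following moves:
\begin{itemize}
\item[(M1)] permute $x_2,\dots,x_r$;
\item[(M2)] for distinct $i,j\ge2$, replace $x_i$ by $x_ix_j$ or by $x_jx_i$;
\item[(M3)] invert all of $x_1,\dots,x_r$;
\item[(M4)] for some $i\ge2$, replace $x_i$ by $x_ix_1$ or by $x_1x_i$;
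\item[(M5)] interchange $x_1$ and $x_2$.
\end{itemize}
The graph $\cN$ is locally finite, and $\Out(F_r)$ acts freely and transitively on its vertices.

\begin{lem}\label{L:moves}
Using edges of types (M1)--(M3) one can invert any single element of a basis. Any two bases with the same leader are joined by a path with edges of types (M1)--(M4).
\end{lem}

\begin{proof}
Since $r\ge3$, we can apply the following sequence of edges of type (M2) to two of $x_2,\dots,x_r$:
\[
(x,y),\quad(xy,y),\quad(xy,x^{-1}),\quad(y,x^{-1}).
\]
Together with (M1) this inverts any $x_i$ with $i\ge2$, and together with (M3) it inverts $x_1$. The second statement follows, since the stabilizer of $x_1$ in $\Aut(F_r)$ is generated by the elementary Nielsen automorphisms, inversions and permutations that fix $x_1$ (see \cite{Wa}).
\end{proof}

\section{Blocking pairs}\label{s:block}

In this paper a \emph{relation} is a symmetric $\Out(F_r)$-invariant relation $\approx$ on $\cV$. The main example is $\approx_0$, where $z\approx_0z'$ means that $z,z'$ are equal or adjacent vertices of $\PP$.

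\begin{df}[Blocking system]
A pair $(p,q)$ of primitive classes \emph{blocks} $\approx$ if, for some basis $X$ and some $K$, there are no $z\approx z'$ with $z$ containing $p_X^K$ and $z'$ containing $q_X^K$. Again the choice of $X$ only affects $K$.

A \emph{blocking system} for $\approx$ assigns to each primitive class $p$, equivariantly under $\Out(F_r)$, a connected subgraph $\cB(p)$ of $\PP$, so that:
\begin{enumerate}
\item $(p,q)$ blocks $\approx$ for every vertex $q$ of $\cB(p)$;
\item $\cB(p)$ and $\cB(p')$ intersect whenever $p,p'$ are adjacent in $\PP$.
\end{enumerate}
\end{df}

For a basis $X$, let $Q(X)$ be the set of primitive classes $x_1w$, where $w$ is a positive word in $x_2,\dots,x_r$ having each of $x_2^2,\dots,x_r^2$ as a subword.

\begin{lem}\label{L:Q}
If $q\in Q(X)$, then $(x_1,q)$ blocks $\approx_0$. The set $Q(X)$ spans a connected subgraph of $\PP$.
\end{lem}

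\begin{proof}
The graph $W=\Wh_X(x_1,q)$ contains all the edges $\{x_i^{-1},x_i\}$, $1\le i\le r$. Fix $i$. For $j\ne i$, read the positive cyclic word $q$ from an occurrence of $x_j$ to the next occurrence of $x_i$. This gives a path in $W$ from $x_j$, through $x_j^{-1}$, to $x_i$, which misses $x_i^{-1}$. So $W-x_i^{-1}$ is connected. Reading backwards shows that $W-x_i$ is connected. Hence $W$ is connected and has no cut vertex. If $z$ contains $x_1^2$ and $z'$ contains $q_X^2$, then $\Wh_X(z,z')\supseteq W$, and Proposition~\ref{P:Wh} excludes $z\approx_0z'$.

Next we observe that
\begin{equation}\label{E:adj}
x_1w\text{ is adjacent to }x_1wx_i\text{ and to }x_1x_iw,\quad\text{for } w\in\langle x_2,\dots,x_r\rangle,\ i\ge2 .
\end{equation}
Indeed, either of the pairs $(x_1w,\,x_1wx_i)$ and $(wx_1,\,wx_1x_i)$ can replace $(x_1,x_i)$ in the basis. Given $x_1w,\,x_1w'\in Q(X)$, pass from $w$ to $ww'$ by appending letters, and then to $w'$ by deleting initial letters. No cancellation occurs, and every intermediate word contains $w$ or $w'$. So this is a path in $Q(X)$.
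\end{proof}

\begin{prop}\label{P:block}
The relation $\approx_0$ has a blocking system.
\end{prop}

\begin{proof}
Fix $p$, and consider the full subgraph of $\PP$ on those $q$ for which $(p,q)$ blocks $\approx_0$. If $X$ has leader $p$, then $Q(X)$ lies in one component $\cB(X)$ of this subgraph. We claim that $\cB(X)=\cB(X')$ whenever $X'$ is obtained from $X$ by one of (M1)--(M4).

For (M1) and (M3) we have $Q(X)=Q(X')$. For the other moves, let $x_i$ be the element that is replaced, and let $w_0$ be the product of the $x_k^2$ with $k\ne1,i$.

Consider (M2). If $x_i'=x_ix_j$, then $x_1(x_ix_j)^2w_0\in Q(X')$ is adjacent to $x_1x_i(x_ix_j)^2w_0\in Q(X)$ by \eqref{E:adj}. If $x_i'=x_jx_i$, use $x_1w_0(x_jx_i)^2$ and $x_1w_0(x_jx_i)^2x_i$.

Consider (M4), and put $y=x_i'$. Take $q=x_1w_0x_i^2$ if $y=x_ix_1$, and $q=x_1x_i^2w_0$ if $y=x_1x_i$. In both cases $q\in Q(X)$, and substitution shows that $q$ is conjugate to $x_1^{-1}yw_0y$. Let $X''$ be $X'$ with its first element inverted. By \eqref{E:adj}, applied in $X''$, the class $q$ is adjacent to $x_1^{-1}yw_0y^2\in Q(X'')$. So $\cB(X)=\cB(X'')$. Also $\cB(X'')=\cB(X')$, by Lemma~\ref{L:moves} and the cases already treated.

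By the claim and Lemma~\ref{L:moves}, the component $\cB(X)$ depends only on $p$. Call it $\cB(p)$. This assignment is equivariant and satisfies (1).

The group $\Out(F_r)$ acts transitively on the edges of $\PP$, so it suffices to check (2) for one edge. Let $w=x_2^2\cdots x_r^2$, and take the adjacent classes $p=x_1w$ and $p'=x_1wx_2$. Then $x_1=pw^{-1}=p'x_2^{-1}w^{-1}$ belongs to both $Q(p,x_2^{-1},\dots,x_r^{-1})$ and $Q(p',x_2^{-1},\dots,x_r^{-1})$.
\end{proof}

\section{Saturated bases}\label{s:sat}

\begin{conv}
In Sections~\ref{ss:twist} and~\ref{ss:switch} we fix a nonempty set $Z\subseteq\cV$ and an integer $K\ge1$. A basis $X$ is \emph{saturated} if every element of $Z$ contains $x_1^K$ in the basis $X$. We write $\cN_p$ for the full subgraph of $\cN$ on the saturated bases with leader $p$.
\end{conv}

\subsection{Twisting along the leader}\label{ss:twist}

Suppose that $p$ avoids $Z$. We will single out a component of $\cN_p$.

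Let $X=(p,x_2,\dots,x_r)$ and $E=\{x_2^{\pm1},\dots,x_r^{\pm1}\}$. A \emph{height function} is a map $h\colon E\to\R$. For integral $h$ define a basis $X^h=(p,x_2^h,\dots,x_r^h)$ by
\[
e^h=p^{-h(e)}\,e\,p^{h(e^{-1})}\qquad(e\in E).
\]
Changing one value of $h$ by $1$ moves $X^h$ along an edge of type (M4).

By Lemma~\ref{L:normal}, no $z\in Z$ lies in $\langle\!\langle p\rangle\!\rangle$. In particular, as a cyclic word,
\[
z=e_1p^{k_1}e_2p^{k_2}\cdots e_mp^{k_m},\qquad m\ge1,\ e_j\in E .
\]
Since $p$ avoids $Z$, we have $|k_j|\le M$ for a constant $M$ depending on $X$ but not on $z$. In the basis $X^h$ the class $z$ has the same form, with $e_j^h$ in place of $e_j$ and with exponents
\[
k_j+h(e_{j+1})-h(e_j^{-1}).
\]
This expression is cyclically reduced, because an exponent is unchanged when $e_{j+1}=e_j^{-1}$. Put
\[
\mu(h)=\min_{z\in Z}\ \max_j\,|h(e_{j+1})-h(e_j^{-1})| .
\]
Then $X^h$ is saturated as soon as $\mu(h)\ge K+M$. Although $Z$ may be infinite, only finitely many sets of pairs $\{e_j^{-1},e_{j+1}\}$ occur. So $\mu$ is a minimum of finitely many seminorms. It is Lipschitz and homogeneous, and $\Sigma(X)=\{\mu>0\}$ is an open cone.

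\begin{lem}\label{L:ray}
Let $h\in\Sigma(X)$ be integral. For all large integers $N$, the bases $X^{Nh}$ lie in one component of $\cN_p$. This component depends only on the component of $\Sigma(X)$ containing $h$.
\end{lem}

\begin{proof}
A path in $\R^E$ with integral endpoints can be followed, within sup-distance $1$, by a lattice path with unit steps and the same endpoints. If $\mu$ is large enough on the original path, the lattice path gives a path in $\cN_p$. Apply this to the segment from $Nh$ to $(N+1)h$, and to $N$ times a fixed path in $\Sigma(X)$ between two integral points.
\end{proof}

Let $U(X)$ be the open convex cone defined by $h(x_i)<h(x_i^{-1})$ for all $i\ge2$. Call $h\in U(X)$ \emph{admissible} if at most one pair of distinct elements of $E$ have equal heights.

\begin{lem}\label{L:adm}
The admissible height functions form a connected dense subset of $U(X)$, and they lie in $\Sigma(X)$.
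\end{lem}

\begin{proof}
They are obtained from $U(X)$ by removing finitely many subspaces of codimension two, which gives the first statement.

For admissible $h$, form a graph with vertex set $h(E)$ and with an edge labelled $x_i$ from $h(x_i)$ to $h(x_i^{-1})$ for each $i\ge2$. It consists of disjoint segments, with at most one identification between endpoints of different segments. So it is a forest. If $\mu(h)=0$, then for some $z\in Z$ the word $e_1\cdots e_m$ labels a closed path in this forest. That word is then trivial, so $z\in\langle\!\langle p\rangle\!\rangle$, a contradiction.
\end{proof}

By these two lemmas, the admissible height functions determine a component $\cC(X)$ of $\cN_p$.

\begin{prop}\label{P:vertex}
The component $\cC(X)$ depends only on the leader $p$ of $X$. We denote it by $\cC(p)$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:moves} it suffices to treat a basis $X'$ obtained from $X$ by one of (M1)--(M4). In each case we find integral admissible height functions $h$ for $X$ and $h'$ for $X'$ such that $X^{Nh}$ and $(X')^{Nh'}$ are adjacent for all $N$. Both bases are saturated for large $N$, so this gives $\cC(X)=\cC(X')$.

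For (M1) and (M4), take any integral admissible $h$, and give corresponding letters the same heights. For (M3), take $h'=-h$ on the common set $E$. This is admissible for $X'$, and $(X')^{Nh'}$ consists of the inverses of the elements of $X^{Nh}$.

For (M2) with $y=x_i'=x_ix_j$, choose $h$ with
\[
h(x_i)<h(x_i^{-1})=h(x_j)<h(x_j^{-1})
\]
and with no other coincidence. Put $h'(y)=h(x_i)$ and $h'(y^{-1})=h(x_j^{-1})$, and keep the other heights. Then $h'\in U(X')$, its only coincidence is $h'(y^{-1})=h'(x_j^{-1})$, and $y^{Nh'}=x_i^{Nh}x_j^{Nh}$. If $y=x_jx_i$, choose instead $h(x_j^{-1})=h(x_i)$, and put $h'(y)=h(x_j)$ and $h'(y^{-1})=h(x_i^{-1})$.
\end{proof}

\subsection{Changing the leader}\label{ss:switch}

Let $a,b$ be adjacent vertices of $\cA(Z)$, represented by the first two elements of a basis $Y=(a,b,y_3,\dots,y_r)$. Choose $n\ge1$ so that no element of $Z$ contains $a^n$ or $b^n$ in $Y$, and put
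\begin{equation}\label{E:x}
x_i=b\,a^n\,y_i\,b^n\,a\quad(3\le i\le r),\qquad X=(a,b,x_3,\dots,x_r).
\end{equation}

We will use the following remark several times. Suppose that the last $r-2$ elements of a basis $(a,b,\dots)$ are multiplied on both sides by elements of $\langle a,b\rangle$. When a cyclically reduced word is rewritten accordingly, no letter of index at least $3$ cancels. Indeed, the element of $\langle a,b\rangle$ between two consecutive such letters which are mutually inverse is nontrivial, and it is merely conjugated.

\begin{lem}\label{L:clean}
\leavevmode
\begin{enumerate}
\item In the basis $X$, no element of $Z$ contains $x_i^{-1}a^kx_i$ or $x_ib^kx_i^{-1}$, where $i\ge3$ and $k\ne0$.
\item The class $c=x_3$ avoids $Z$, and no element of $Z$ is conjugate into $\langle a,c\rangle$ or into $\langle b,c\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
The words in (1) would give, in the basis $Y$, the subwords $y_i^{-1}a^{-n}b^{-1}a^kba^ny_i$ and $y_ib^nab^ka^{-1}b^{-n}y_i^{-1}$. These contain $a^n$ and $b^n$ respectively.

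The word $c_Y$ is cyclically reduced and contains $a^n$, so $c$ avoids $Z$. Suppose that $z\in Z$ is conjugate into $\langle a,c\rangle$. It is not a power of $a$, so by (1) it contains $ca^kc$ for some $k\in\Z$. In the basis $Y$ this gives the reduced form of $y_3b^na^{k+1}ba^ny_3$, which contains $a^n$. Likewise, if $z$ is conjugate into $\langle b,c\rangle$, then it contains some $cb^kc$. This gives the reduced form of $y_3b^nab^{k+1}a^ny_3$, which contains $b^n$. Both contradict the choice of $n$.
\end{proof}

\begin{lem}\label{L:switch}
Suppose in addition that no element of $Z$ is conjugate into $\langle a,b\rangle$. Then $\cC(a)$ and $\cC(b)$ are joined by a path of saturated bases, each with leader $a$ or $b$.
\end{lem}

\begin{proof}
Every $z\in Z$ contains some $x_i$ with $i\ge3$. Define a height function for $X$ by $h(x_i)=-i$ for $i\ge3$, with all other heights equal to $0$. By Lemma~\ref{L:clean}(1), each $z\in Z$ contains a word $ea^kx_i$ with $e\in E$ and $e^{-1}\ne x_i$. Since $x_i$ is the only letter of height $-i$, we get $h\in\Sigma(X)$. Also $h$ lies in the closure of $U(X)$, and $\Sigma(X)$ is open. By Lemmas~\ref{L:ray} and~\ref{L:adm}, for large $N$,
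\[
X^{Nh}=\bigl(a,\,b,\,(a^{iN}x_i)_{i\ge3}\bigr)\in\cC(a).
\]
Symmetrically, use the basis $(b,a,x_3,\dots,x_r)$, giving $x_i^{-1}$ height $i$ for $i\ge 3$ and all other letters height $0$. For large $N$ this yields
\[
\bigl(b,\,a,\,(x_ib^{iN})_{i\ge3}\bigr)\in\cC(b).
\]

Let $M$ bound the exponents of $a$ and $b$ in the elements of $Z$, written in $X$, and let $N\ge K+M$. We claim that $\bigl(a,b,(a^{iN}x_ib^{l_i})_{i\ge3}\bigr)$ is saturated for all integers $l_3,\dots,l_r$.

Each $z\in Z$ contains a word $x_j^{\pm1}wx_i$ with $i,j\ge3$ and $w\in\langle a,b\rangle$. In the new basis $w$ is replaced by $b^{-l_j}wa^{-iN}$ if the sign is $+$, and by $a^{jN}wa^{-iN}$ if the sign is $-$. In the first case, and in the second if $w\notin\langle a\rangle$, the reduced word ends in a power of $a$ with exponent at least $iN-M$ in absolute value. In the remaining case $j\ne i$ by Lemma~\ref{L:clean}(1), and we get a power of $a$ with exponent at least $N-M$ in absolute value. This proves the claim. Symmetrically, every basis $\bigl(b,a,(a^{k_i}x_ib^{iN})_{i\ge3}\bigr)$ is saturated.

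Now start at $X^{Nh}$ and raise each $l_i$ from $0$ to $iN$ in unit steps. Interchange $a$ and $b$. Then lower each $k_i$ from $iN$ to $0$. This is the required path.
\end{proof}

\begin{prop}\label{P:edge}
If $a,b$ are adjacent vertices of $\cA(Z)$, then $\cC(a)$ and $\cC(b)$ are joined by a path of saturated bases whose leaders are within distance $1$ of $a$ in $\PP$.
\end{prop}

\begin{proof}
Take $c$ as in Lemma~\ref{L:clean}(2). Apply Lemma~\ref{L:switch} to the pair $(a,c)$ and to the pair $(c,b)$, making the choice \eqref{E:x} afresh for each.
\end{proof}

\subsection{Pushing paths}

\begin{df}[Push]
Let $\cA,\cA'$ be subgraphs of $\PP$. A \emph{$D$-push} from $\cA$ to $\cA'$ is a map $p\mapsto p^*$ on vertices such that $d_\PP(p,p^*)\le D$ and such that, whenever $p,p'$ are adjacent in $\cA$, their images are joined by a path in $\cA'$ which stays within $\PP$-distance $D$ of $p$.
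\end{df}

A composition of two $D$-pushes is a $2D$-push. The following theorem is the main technical step.

\begin{thm}\label{T:tech}
Let $\approx$ be a relation with a blocking system. For $Z\subseteq\cV$ put
\[
Z^+=\{z'\in\cV: z'\approx z\text{ for some }z\in Z\}.
\]
Then there is a constant $D$ such that, for every nonempty $Z\subseteq\cV$, there exists a $D$-push from $\cA(Z)$ to $\cA(Z^+)$.
\end{thm}

\begin{proof}
Since $\Out(F_r)$ acts freely and transitively on the vertices of $\cN$, we can choose equivariantly a vertex $q(X)\in\cB(x_1)$ for each basis $X$. We can also choose equivariantly, for each oriented edge $(X,X')$ of $\cN$, a path $\pi(X,X')$ from $q(X)$ to $q(X')$ in the connected graph $\cB(x_1)\cup\cB(x_1')$.

There are finitely many orbits of oriented edges. Hence there is $D$ such that each $\pi(X,X')$ lies within distance $D-1$ of $x_1$. For the same reason a single $K$ witnesses all the blocking conditions that occur: for a vertex $q$ of $\pi(X,X')$, either that of $(x_1,q)$ in the basis $X$, or that of $(x_1',q)$ in the basis $X'$. Neither $D$ nor $K$ depends on $Z$.

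Suppose that $X$ and $X'$ are saturated for $Z$ and this $K$. Let $q$ be a vertex of $\pi(X,X')$, say with $q\in\cB(x_1)$. Every $z\in Z$ contains $x_1^K$, so no $z'\in Z^+$ contains $q_X^K$. The case $q\in\cB(x_1')$ is the same. Thus $\pi(X,X')$ lies in $\cA(Z^+)$. In particular $q(X)$ avoids $Z^+$ whenever $X$ is saturated, since that conclusion uses only the saturation of $X$.

For each vertex $p$ of $\cA(Z)$ choose $X_p\in\cC(p)$, and put $p^*=q(X_p)$. If $p,p'$ are adjacent, Proposition~\ref{P:edge} joins $X_p$ to $X_{p'}$ by a path of saturated bases with leaders within distance $1$ of $p$. Concatenating the corresponding paths $\pi(X,X')$ completes the proof.
\end{proof}

\section{High powers and geodesics}\label{s:powers}

To reach prescribed boundary points we need to know that a class far from a ball avoids that ball.

\begin{lem}\label{L:power}
For each $L\ge1$ there is $C_L$ with the following property. Given vertices $o,p$ of $\PP$ and a basis $X$, there is $M$ such that, if a class $z$ contains $p_X^M$ and has cyclic length at most $L$ in a basis $Y=(y_1,\dots,y_r)$, then $p$ is within distance $C_L$ of a geodesic of $\PP$ from $o$ to $y_1$.
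\end{lem}

\begin{proof}
By Lemma~\ref{L:bcc} we may assume that $o$ is represented by an element of $X$. Conjugate $Y$ so that $y_1$ is cyclically reduced in $X$. If $z$ is a power of $p$, then $p$ has cyclic length at most $L$ in $Y$, so $d_\PP(p,y_1)$ is bounded in terms of $L$. Assume that it is not.

A common subword of powers of $z_X^{\pm1}$ and of $p_X$ then has length less than $|z_X|+|p_X|$, by the Fine--Wilf periodicity lemma. So, after inverting $z_X$ if necessary, $p_X^{M-1}$ is a subword of a cyclic permutation of $z_X$. The cyclic word $z_X$ is a concatenation of at most $L$ subwords of the reduced $X$-words for the $y_i^{\pm1}$. Put $m=|p_X|+1$. If $M$ is large, one of these reduced words therefore has $p_X^{m+2}$ as a subword.

Let $\Gamma_0$ be the wedge of $r$ loops subdivided and labelled by the reduced words for $y_1,\dots,y_r$. The labelling defines a homotopy equivalence from $\Gamma_0$ to the rose of $X$. Factor it into Stallings folds $\Gamma_0\to\Gamma_1\to\cdots$, each identifying one pair of edges and one pair of vertices. Every vertex of $\Gamma_0$ has two outgoing edges with different labels. This persists under folding, so no $\Gamma_k$ has a vertex of degree one.

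Give all edges length one and perform the folds continuously. The resulting maps are $1$-Lipschitz and preserve the length of the loop $y_1$. Hence the Lipschitz distance between two of the graphs, after rescaling to volume one, is the logarithm of the ratio of their volumes. So the graphs lie on a geodesic of Outer space. Its endpoints project near $y_1$ and $o$.

The graph $\Gamma_0$ contains an embedded arc labelled $p_X^m$. Mark the $m+1$ endpoints of the copies of $p_X$ on it. Let $\Gamma_k$ be the first graph in which two marked vertices coincide. Then $\Gamma_k$ has at least $m$ vertices, and it has an immersed loop labelled by a positive power of $p_X$. The map from $\Gamma_k$ to the rose is a homotopy equivalence, so this loop is an iterate of the immersed loop representing $p$. The latter thus has length $|p_X|<m$, and lies in a proper subgraph of $\Gamma_k$. So $p$ is at bounded distance from the projection of $\Gamma_k$, and Proposition~\ref{P:known}(4) applies.
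\end{proof}

\begin{lem}\label{L:level}
Let $\cY$ be $\PP$ or $\CS$, and let $B(o,j)$ denote the set of vertices at $\cY$-distance at most $j$ from $o$. There is an integer $C_0\ge0$ such that $p$ avoids $B(o,j)$ whenever $d_\cY(o,p)>j+C_0$.
\end{lem}

\begin{proof}
Suppose that $p$ does not avoid $B(o,j)$. By Lemma~\ref{L:power} with $L=1$, the vertex $p$ is uniformly close to a geodesic of $\PP$ from $o$ to some $z\in B(o,j)$. By Proposition~\ref{P:known}(2), it is uniformly close in $\cY$ to a geodesic of $\cY$ from $o$ to $z$.
\end{proof}

\section{Paths in the boundary}\label{s:paths}

\subsection{Passing to the limit}

\begin{prop}\label{P:limit}
Let $\cY$ be $\PP$ or $\CS$. Suppose there is an integer $D$ such that, for all $o$ and all $j\ge0$, there exists a $D$-push from $\cA(B(o,j))$ to $\cA(B(o,j+1))$. Then $\cY$ has property $\LL$.
\end{prop}

\begin{proof}
Fix $o$, write $\cA_j=\cA(B(o,j))$, and fix a $D$-push from each $\cA_j$ to $\cA_{j+1}$. Distances and Gromov products are taken in $\cY$; recall that $d_\cY\le d_\PP$. Every point of $\cA_k$ is at distance at least $k$ from $o$. By \eqref{E:rho}, if $x\in\cA_k$ and $d(x,x')\le D+2$, then
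\begin{equation}\label{E:small}
\varrho_o(x,x')=O(e^{-\varepsilon k}).
\end{equation}
Hence, for a vertex $p$ of $\cA_j$, the successive pushes of $p$ converge to a point $\omega_j(p)\in\partial\cY$. By construction $\omega_j(p)=\omega_{j+1}(p^*)$.

\smallskip
\noindent\textbf{Claim.} If $p,p'$ are adjacent in $\cA_j$, then $\omega_j(p)$ and $\omega_j(p')$ are joined by a path in $\partial\cY$ on which $(\cdot\,|p)_o\ge j-O(1)$.
\smallskip

We define paths $f_k\colon[0,1]\to\cA_k$ for $k\ge j$. Each comes with a finite subdivision of $[0,1]$, whose intervals are mapped to edges or to vertices. Let $f_j$ be the edge from $p$ to $p'$. At each subdivision point $t$ of $f_k$, put $f_{k+1}(t)=f_k(t)^*$. Between consecutive subdivision points let $f_{k+1}$ follow the path provided by the push, or be constant if $f_k$ is, and subdivide further.

We have $d(f_k(t),f_{k+1}(t))\le D+1$. By \eqref{E:small}, $f_k(t)$ converges to a point $f(t)\in\partial\cY$, and $\varrho_o(f_k(t),f(t))=O(e^{-\varepsilon k})$ uniformly in $t$. If $t,t'$ lie in equal or adjacent intervals of the $k$-th subdivision, it follows that $\varrho_o(f(t),f(t'))=O(e^{-\varepsilon k})$. So $f$ is continuous. Finally $\varrho_o(p,f(t))=O(e^{-\varepsilon j})$, which proves the claim.

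Put $j(p)=d(o,p)-C_0-D-2$. If $j(p)\ge0$, then by Lemma~\ref{L:level} all vertices within distance $D+1$ of $p$ lie in $\cA_{j(p)}$. In this case put $\zeta(p)=\omega_{j(p)}(p)$.

Let $p,p'$ be adjacent in $\PP$, with $0\le j(p)\le j(p')$. If $j(p')=j(p)$, the claim applies to the edge between them. Otherwise $j(p')=j(p)+1$ and $\zeta(p)=\omega_{j(p')}(p^*)$. A geodesic of $\PP$ from $p^*$ to $p'$ has length at most $D+1$ and lies in $\cA_{j(p')}$, so the claim applies to each of its edges. In both cases $\zeta(p)$ and $\zeta(p')$ are joined by a path on which $(\cdot\,|p)_o\ge d(o,p)-O(1)$.

Now let $\xi\ne\eta$ be points of $\partial\cY\subseteq\partial\PP$. Join them by a uniform quasigeodesic edge path $(p_k)_{k\in\Z}$ in $\PP$. By Proposition~\ref{P:known}(2) and (3), it converges to $\xi$ and $\eta$ in $\cY$, and $(p_k|\xi)_o\ge(\xi|\eta)_o-O(1)$. So there is a constant $C'$, independent of $o$, such that all $j(p_k)$ are nonnegative when $(\xi|\eta)_o\ge C'$. In that case Lemma~\ref{L:concat} gives the required path.

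If $(\xi|\eta)_o<C'$, then any path from $\xi$ to $\eta$ satisfies the inequality in $\LL$ with constant $C'$. One exists by the previous case, applied at a vertex $o'$ so close to a third boundary point that $(\xi|\eta)_{o'}\ge C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
For the relation $\approx_0$ and balls in $\PP$ we have $B(o,j)^+=B(o,j+1)$. By Proposition~\ref{P:block}, Theorem~\ref{T:tech} and Proposition~\ref{P:limit}, the graph $\PP$ has property $\LL$. Hence so does $\FF$, and Lemma~\ref{L:conseq} gives (1)--(3).
\end{proof}

\subsection{The co-surface graph}

\begin{proof}[Proof of Theorem~\ref{T:B} for $\CS$]
Up to homeomorphism there are finitely many pairs consisting of a surface with one boundary component and fundamental group $F_r$, and a simple closed curve on it. So there is $L\ge1$ such that, on every marked surface, the boundary and any given simple closed curve both have cyclic length at most $L$ in some basis. Define $z\approx z'$ on $\cV$ to mean that both have cyclic length at most $L$ in a common basis.

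Suppose that $(p,q)$ does not block $\approx$. Then there are $z\approx z'$ containing arbitrarily high powers of $p$ and of $q$ respectively. Let $y$ be the leader of a basis in which both are short. Apply Lemma~\ref{L:power} to $p$ with basepoint $q$, and to $q$ with basepoint $p$. With distances in $\PP$, this gives
\[
d(q,p)+d(p,y)\le d(q,y)+2C_L,\qquad d(p,q)+d(q,y)\le d(p,y)+2C_L .
\]
Adding these, we get $d(p,q)\le2C_L$.

The graph $\PP$ has property $\LL$, so it is one-ended by Lemma~\ref{L:conseq}. Let $\cB(p)$ be the unique unbounded component of the full subgraph of $\PP$ on the vertices at distance greater than $2C_L$ from $p$. This is equivariant, and $(p,q)$ blocks $\approx$ for all $q\in\cB(p)$. For adjacent $p,p'$, both $\cB(p)$ and $\cB(p')$ contain the unbounded component of the complement of a larger ball. Thus $\approx$ has a blocking system.

If $z,z'$ are adjacent in $\CS$, and $\gamma$ is the boundary of a marked surface on which both are simple, then $z\approx\gamma\approx z'$. Also $z\approx z$ for every primitive $z$. So balls in $\CS$ satisfy $B(o,j+1)\subseteq B(o,j)^{++}$. Two applications of Theorem~\ref{T:tech} give a $2D$-push from $\cA(B(o,j))$ to $\cA(B(o,j)^{++})\subseteq\cA(B(o,j+1))$. Proposition~\ref{P:limit} and Lemma~\ref{L:conseq} finish the proof.
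\end{proof}

\subsection{The free splitting complex}

\begin{proof}[Proof of Theorem~\ref{T:B} for $\FS$]
Let $\Lambda\subset\partial\FS$ be the invariant copy of $\partial\FF$. By Theorem~\ref{T:A}, it is path connected and remains so after removing any point. Fix distinct $\xi_1,\xi_2\in\Lambda$ and a vertex $y_0$ of $\FS$.

The group $\Out(F_r)$ acts on $\FS$ with finitely many orbits of edges and with finitely generated vertex stabilizers (see \cite{Le} for their structure). Choose representatives $v_i$ of the vertex orbits. Let $S$ be a finite symmetric set containing generators of their stabilizers and, for each orbit of oriented edges, an element $s$ such that some $(v_i,sv_j)$ lies in that orbit. If $gv_i$ and $g'v_j$ are adjacent, then $g^{-1}g'\in\operatorname{Stab}(v_i)\,S\operatorname{Stab}(v_j)$. Hence every edge path in $\FS$ is followed, in order and within uniformly bounded distance, by a sequence $g_ky_0$ with $g_k^{-1}g_{k+1}\in S$.

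\smallskip
\noindent\textbf{Claim.} For $\theta,\theta'\in\Lambda$ and $b\ge0$ there is $b'$ with the following property. If a vertex $u$ satisfies $(u|\theta)_{y_0}\le b$ and $(u|\theta')_{y_0}\le b$, then $(u|\,\cdot)_{y_0}\le b'$ on some path in $\Lambda$ from $\theta$ to $\theta'$.
\smallskip

Otherwise there are such vertices $u_n$ for which $(u_n|\,\cdot)_{y_0}$ exceeds $n$ somewhere on every path from $\theta$ to $\theta'$. Fix one path. It is compact, so a subsequence of $u_n$ converges to a point $\chi$ on it, and $\chi\ne\theta,\theta'$. Take a path in $\Lambda$ from $\theta$ to $\theta'$ that misses $\chi$. On this path $(u_n|\,\cdot)_{y_0}$ is uniformly bounded along the subsequence. This contradiction proves the claim.

Fix a vertex $o$. For each $g\in\Out(F_r)$ choose $\zeta(g)\in\{g\xi_1,g\xi_2\}$ with $(o|\zeta(g))_{gy_0}=O(1)$. For $s\in S$ we then also have $(o|\zeta(gs))_{gy_0}=O(1)$. Apply the claim to the finitely many pairs $(\xi_i,s\xi_j)$, with $u=g^{-1}o$, and translate by $g$. We obtain a path from $\zeta(g)$ to $\zeta(gs)$ on which $(o|\,\cdot)_{gy_0}=O(1)$. Equivalently, on this path
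\[
(\cdot\,|gy_0)_o\ge d(o,gy_0)-O(1).
\]
Given distinct $\xi,\eta\in\partial\FS$, follow a uniform quasigeodesic between them by a sequence $g_ky_0$ as above. Lemma~\ref{L:concat} now gives property $\LL$, and Lemma~\ref{L:conseq} gives the remaining conclusions.
\end{proof}

\end{document}
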